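\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ind}{Ind}
\newcommand{\step}[1]{\par\vspace{2mm}\underline{#1}.\par\vspace{1mm}}

\begin{document}

\title{Liouville orbits and the Seifert problem in contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Seifert conjecture fails for contact vector fields. Every closed, connected contact manifold of dimension at least five carries a nowhere vanishing contact vector field with exactly one periodic orbit. Many of them, including the standard spheres $S^7,S^{11},\dots$, carry one with no periodic orbit at all. As an application of the method, we show that in these dimensions every closed hypersurface transverse to the contact structure is $C^0$-close to one whose characteristic foliation has no closed leaves.
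\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Seifert}, Seifert asked whether a nowhere vanishing vector field on $S^3$ must have a periodic orbit. The question has since been studied on other manifolds and for flows preserving a geometric structure; see the survey \cite{Ginzburg}.

\begin{definition}
A vector field is \textbf{aperiodic} if it has no zeros and no periodic orbits.
\end{definition}

Smooth aperiodic vector fields exist on every closed, connected manifold of dimension at least three with zero Euler characteristic, by work of Wilson \cite{Wilson} and K.~Kuperberg \cite{KK}. G.~Kuperberg \cite{GK} found volume preserving $C^1$ examples in dimension three. Ginzburg \cite{Ginzburg} and Herman \cite{Herman} found smooth Hamiltonian examples on compact energy levels of dimension at least five, and Ginzburg and G\"urel \cite{GG} found a $C^2$ Hamiltonian on $\R^4$ with an aperiodic compact level.

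In contact geometry, work on the question has concentrated on Reeb vector fields, which are the contact vector fields with positive Hamiltonian. For these the Weinstein conjecture predicts a periodic orbit. There is one on every standard sphere \cite{Rabinowitz}, and there are at least two on every closed $3$-manifold \cite{Taubes,CGH}. Geiges, R\"ottgen and Zehmisch \cite{GRZ} showed that in higher dimensions a Reeb orbit can be trapped in a Darboux ball containing no periodic orbit, but their trap changes the way other orbits cross the ball.

This paper treats the Seifert problem for arbitrary contact vector fields. The only aperiodic examples previously known to us are the evident ones, such as irrational flows of free contact torus actions and lifts of aperiodic flows to cosphere bundles. We prove the following.

\begin{theorem}\label{main}
Let $(M^{2n+1},\xi)$ be a closed, connected contact manifold with $n\geq 2$.
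\begin{enumerate}[(a)]
\item $M$ carries a nowhere vanishing contact vector field with exactly one periodic orbit.
\item If $n\geq 3$ and $\xi$ is supported by an open book whose Weinstein page $W$ satisfies $(-1)^n\chi(W)\leq 0$, then $M$ carries an aperiodic contact vector field.
\item For all large $k$, the contact connected sum of $M$ with $k$ copies of $S^{n-1}\times S^{n+2}=\partial(D^*S^{n-1}\times D^4)$ carries an aperiodic contact vector field.
\end{enumerate}
\end{theorem}

All of these vector fields are $C^\infty$. Taking the page in (b) to be a ball gives:

\begin{corollary}
For every $k\geq 1$, the standard contact sphere $S^{4k+3}$ carries an aperiodic contact vector field.
\end{corollary}

Our starting point is an observation of Breen \cite{Breen}, who used it to prove that hypersurfaces with Morse-Smale characteristic foliation are convex: a hyperbolic periodic orbit of a characteristic foliation is Liouville. That is, its return map multiplies the contact form by a number $C\neq 1$. A contact vector field directs the characteristic foliation on the zero set of its Hamiltonian $H$, and near such an orbit $H$ is multiplied by roughly $C$ at each turn. So nearby trajectories with $H\neq 0$ cannot close up, however we disturb them, as long as we nearly preserve $H$. It is therefore enough for a plug to match its entrance with its exit on the single level $H=0$. This leads to the following statement.

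\begin{proposition}\label{destroy}
Let $X$ be a contact vector field in dimension $2n+1\geq 5$, and let $\gamma$ be a hyperbolic periodic orbit tangent to $\xi$. Suppose that $N$ is a compact neighborhood of $\gamma$ and that $X\phi>0$ on $N\setminus\gamma$ for some function $\phi$. Then $X$ can be changed in the interior of $N$ to a contact vector field with no zero or periodic orbit contained in $N$.
\end{proposition}

To prove Theorem \ref{main}, we collect the zeros of a contact vector field into two Liouville domains, trade them for hyperbolic periodic orbits, and apply Proposition \ref{destroy}. The same plug also gives the analogue of Wilson's theorem for characteristic foliations.

\begin{theorem}\label{hyp}
Let $\Sigma^{2n}\subset(M^{2n+1},\xi)$, $n\geq 2$, be a closed, oriented hypersurface transverse to $\xi$. Then there is an arbitrarily $C^0$-small isotopy, through hypersurfaces transverse to $\xi$, from $\Sigma$ to a hypersurface whose characteristic foliation has no closed leaves.
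\end{theorem}

\begin{remark}
The original foliation may have infinitely many closed leaves, or be robustly transitive as in the examples of Chaidez \cite{Chaidez}. The $C^0$-small perturbations of Honda and Huang \cite{HH} also remove all closed leaves, but they do so by creating singular points.
\end{remark}

\begin{remark}
We leave two questions open. We prove nothing in dimension three, and we do not know whether the orbit in Theorem \ref{main}(a) can always be removed. Proposition \ref{obstruction} shows that our method cannot remove it on $S^{4k+1}$.
\end{remark}

Section \ref{background} reviews contact vector fields, Liouville domains and open books. Section \ref{proof} proves Proposition \ref{destroy} and then Theorem \ref{main}. Theorem \ref{hyp} and Proposition \ref{obstruction} are proved in Section \ref{applications}.

\section{Background material}\label{background}

Our general references are \cite{Geiges} and \cite{CE}. Contact structures are co-oriented and all objects are smooth.

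\subsection{Contact vector fields}

Let $\alpha$ be a contact form with Reeb vector field $R$. The contact vector field $X$ with Hamiltonian $H$ is given by
\begin{equation}\label{cvf}
\alpha(X)=H,\qquad i_Xd\alpha=g\,\alpha-dH,\qquad g:=dH(R).
\end{equation}
Thus $\mathcal L_X\alpha=g\alpha$ and $XH=gH$, and the set $\Sigma_X=\{H=0\}$ is invariant. Wherever $X\neq0$, this set is a hypersurface transverse to $\xi$ whose characteristic foliation is directed by $X$.

Replacing $\alpha$ by $e^f\alpha$ replaces $g$ by $g+Xf$. So the integral of $g$ against an invariant measure does not depend on $\alpha$. We call a zero of $X$ \textbf{positive} or \textbf{negative} according to the sign of $g$. The \textbf{multiplier} of a periodic orbit $\gamma$ is $C(\gamma)=\exp\int_\gamma g\,dt$. For a hyperbolic zero or periodic orbit $x$, we write $\ind(x)$ for the dimension of its stable manifold, including the flow direction.

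\begin{proposition}[{\cite[Proposition 1.7 and its proof]{Breen}}]\label{breen}
Let $\gamma\subset\Sigma_X^{2n}$ be a hyperbolic periodic orbit. Then $C(\gamma)$ is an eigenvalue of the linearized return map in $\Sigma_X$, so $C(\gamma)\neq1$. If $C(\gamma)>1$, the stable manifold of $\gamma$ in $\Sigma_X$ has dimension at most $n$.
\end{proposition}

Let $\mu$ be the standard contact form on $\R^{2n-1}_y$. It is preserved by the Heisenberg translations and is multiplied by $r^2$ under the Heisenberg dilation $\delta_r$. The homogeneous Darboux theorem provides flow boxes.

\begin{lemma}[{\cite[Theorem 21.3.1]{Hormander}}]\label{box}
Near a point of $\Sigma_X$ at which $X\neq0$, there are coordinates $(t,h,y)\in\R\times\R\times\R^{2n-1}$ in which $\xi=\ker(h\,dt+\mu)$ and $X=\partial_t$.
\end{lemma}

Suppose that $\theta$ is a function with $R\theta>0$. Then $\alpha$ restricts to a Liouville form on each level set of $\theta$. Let $Z$ denote the levelwise Liouville vector field. We have $i_Zd\alpha=\alpha-d\theta/R\theta$, since the two sides agree on the level sets and vanish on $R$. Evaluating on $X$ gives
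\begin{equation}\label{monotone}
X\theta=(R\theta)\,(H-ZH).
\end{equation}
If $H$ vanishes on a level set, then $X=gZ$ there by \eqref{cvf}.

\subsection{Liouville domains}

Let $(W^{2n},\lambda)$ be a Liouville domain with Liouville vector field $Z$. Its \textbf{core} is the union of the trajectories that never reach $\partial W$. The core is compact and has measure zero.

\begin{definition}
We call $(W,\lambda)$ \textbf{simple} if the chain recurrent set of $Z$ consists of finitely many hyperbolic zeros and periodic orbits. These are its \textbf{critical elements}.
\end{definition}

We use the standard theory of Lyapunov functions \cite{Conley,Meyer}. The critical elements of a simple domain can be ordered so that connecting trajectories run from earlier elements to later ones. For any such order there is a function $\phi$, constant on $\partial W$, which takes increasing values on the critical elements and satisfies $Z\phi>0$ elsewhere. Its regular sublevel sets are Liouville subdomains. A cobordism between two regular levels which contains no periodic orbit is Weinstein. We will twice use the following observation.

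\begin{lemma}\label{return}
Let $x$ be a zero or periodic orbit of a vector field $X$, let $N$ be a compact neighborhood of $x$, and suppose that $X\phi>0$ on $N\setminus x$. For every neighborhood $U$ of $x$ there is a neighborhood $U'$ such that each trajectory segment in $N$ with both ends in $U'$ is contained in $U$.
\end{lemma}

\begin{proof}
The function $\phi$ is constant on $x$. It increases by a definite amount along any segment that starts close to $x$ and leaves $U$.
\end{proof}

For a vector field $V$ on a manifold $L$, put $\lambda_V=p\,dq-d\langle p,V(q)\rangle$ on $T^*L$. A zero of index $k$ is \textbf{standard} if near it $\lambda=\lambda_V$, where $L=\R^n$ and $V$ is linear and diagonal, with $k$ eigenvalues equal to $-1$ and $n-k$ equal to $\frac12$. This is the usual model of a Weinstein handle.

\begin{lemma}[{\cite[Proposition 11.8 and Chapter 12]{CE}}]\label{moves}
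The completions of Liouville homotopic domains can be identified so that the two forms differ by $df$, with $f$ compactly supported. Each of the following can be achieved by a Liouville homotopy.
\begin{enumerate}[(i)]
\item Making the zeros of a Weinstein domain standard, while keeping their order.
\item \textbf{Regluing}: composing the holonomy of $Z$ across the boundary of a Liouville subdomain with a contactomorphism which is contact isotopic to the identity.
\item Removing the two zeros of a Weinstein cobordism that has exactly two, if they have consecutive indices and are joined by a single, transversely cut out trajectory.
\end{enumerate}
In (ii) and (iii), the form changes only by constant factors away from the collar or cobordism involved.
\end{lemma}

Contact vector fields span every tangent space. So generic regluings between consecutive critical elements make all stable and unstable manifolds of a simple domain transverse.

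The next lemma lets us prescribe the flow on an invariant Lagrangian; compare \cite[Section 12.3]{CE}.

\begin{lemma}\label{lift}
Let $L$ be $\R^n$ or $\R\times T^{n-1}$, with the flat metric. Let $V_0$ and $V$ be vector fields on $L$ which agree outside a compact set, and suppose that the symmetric parts of $DV_0$ and $DV$ are at most $\frac34$. Then there is a compactly supported function $F$, supported as close to the zero section over $\operatorname{supp}(V-V_0)$ as we like, such that the Liouville vector field $Z$ of $\lambda_{V_0}-dF$ equals $V$ on the zero section and satisfies $Z|p|^2\geq\frac12|p|^2$. Near the zero section, $\lambda_{V_0}-dF=\lambda_V$.
\end{lemma}

\begin{proof}
Take $F=\beta(|p|)\langle p,V-V_0\rangle$, where $0\leq\beta\leq1$ is a cutoff function equal to $1$ near $0$. Along $Z$ we have $\dot p=p-\big((1-\beta)DV_0+\beta DV\big)^Tp$.
\end{proof}

\subsection{Open books}

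Every closed, connected contact manifold $M^{2n+1}$ is supported by an open book with a connected Weinstein page $W$ \cite{GirouxICM,HH}. We may assume that $W$ has one $0$-handle and that its handles are attached in order of index. The boundary connected sum of pages corresponds to the contact connected sum. In particular we may \textbf{stabilize}, replacing $W$ by $W\natural D^*S^n$ without changing $(M,\xi)$. This increases $(-1)^n\chi(W)$ by one.

Let $B$ be the binding and let $\theta:M\setminus B\to\R/2\pi\Z$ be the fibration. The following construction is due to Giroux; see also \cite{CM}.

\begin{lemma}\label{bookflow}
There is a contact vector field $Y$ on $M$ with these properties.
\begin{enumerate}[(i)]
\item $\Sigma_Y$ is the union of $B$ and the pages $\theta=0$ and $\theta=\pi$. Off $\Sigma_Y$, both $Y\theta$ and the Hamiltonian of $Y$ have the sign of $\sin\theta$.
\item $Y$ is a positive multiple of the Liouville vector field of $W$ on the page $\theta=0$, and a negative multiple on the page $\theta=\pi$. It crosses $B$ from the first page to the second.
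\end{enumerate}
In particular, $Y$ has no periodic orbits. Its zeros are hyperbolic, and they are positive on the first page and negative on the second.
\end{lemma}

\begin{proof}
On $M\setminus B$ there is a contact form $\alpha$ with $R\theta>0$ which makes the pages $\theta=0,\pi$ into completions of $W$, and which equals $d\theta+r^{-2}\alpha_B$ in polar coordinates around $B$ \cite{GirouxIdeal}. In these coordinates $Z=-\frac r2\partial_r$. Choose $u(r)>0$ with $(r^2u)'>0$, equal to $1/r$ near $B$ and constant outside the coordinate neighborhood. Then $u-Zu>0$.

Let $Y$ have Hamiltonian $u\sin\theta$. With respect to the smooth form $r^2\alpha$ near $B$ the Hamiltonian is $r\sin\theta$, so $Y$ extends smoothly over $B$ and is transverse to $B$ in $\Sigma_Y$. The remaining claims follow from \eqref{monotone} and the sentence after it.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

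Throughout this section $n\geq2$.

\subsection{Destroying a Liouville orbit}

The plug below uses Wilson's mirror symmetry \cite{Wilson}. Plugs and traps with rotational symmetry have been used for Hamiltonian and Reeb flows in \cite{Cieliebak,Ginzburg,GRZ}.

\begin{lemma}\label{plug}
In the coordinates of Lemma \ref{box}, let $Q=[-\tau,\tau]\times Q'$ be a compact neighborhood of the origin, and let $\Lambda>1$. There is a contact vector field $X'$, equal to $\partial_t$ outside a compact subset of the interior of $Q$, with the following properties.
\begin{enumerate}[(i)]
\item No zero or periodic orbit of $X'$ is contained in $Q$.
\item The trajectory entering $Q$ at $(-\tau,0,0)$ never leaves.
\item If a trajectory enters at $(-\tau,h,y)$ and leaves at $(\tau,h_1,y_1)$, then $\Lambda^{-1}|h|\leq|h_1|\leq\Lambda|h|$. If $h=0$, then $y_1=y$.
\item The vector fields $(1-s)\partial_t+sX'$, $0\leq s\leq1$, have no zeros.
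\end{enumerate}
\end{lemma}

\begin{proof}
Take a small knot near the origin of $\R^{2n-1}$ which is positively transverse to $\ker\mu$, and let $\ell$ be the integral of $\mu$ over it. By the neighborhood theorem, there are coordinates $\vartheta_1\in\R/\ell\Z$ along the knot and action-angle coordinates $(r_j,\vartheta_j)$, $2\leq j\leq n$, normal to it, such that
$$
\mu=\kappa\,\Big(d\vartheta_1+\sum_{j} r_j\,d\vartheta_j\Big),\qquad \kappa=1\text{ on the knot}.
$$
Shrink the neighborhood until $\sup\kappa/\inf\kappa<\Lambda$. Fix a small $r^0=(r^0_2,\dots,r^0_n)$ with positive entries and with $2\pi r_2^0/\ell$ irrational. After a small Heisenberg translation, the torus $\{r=r^0\}$ passes through $y=0$.

Put $\bar h=h/\kappa$, so that $\xi$ is the kernel of $\bar h\,dt+d\vartheta_1+\sum r_j\,d\vartheta_j$. With respect to this form, a Hamiltonian $K(t,\bar h,r)$ generates
\begin{equation}\label{plugfield}
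X'=K_{\bar h}\,\partial_t-K_t\,\partial_{\bar h}+\sum_jK_{r_j}\,\partial_{\vartheta_j}+\Big(K-\bar hK_{\bar h}-\sum_jr_jK_{r_j}\Big)\partial_{\vartheta_1}.
\end{equation}
This vector field preserves $K$ and $r$, and $K=\bar h$ gives $\partial_t$.

Choose functions $\eta_1,\eta_2$ of $\bar h$ with small compact support. We take $\eta_1$ odd, with $\eta_1'\leq1$ and equality exactly at $0$, and we take $\eta_2$ even and equal to $1$ near $0$. Choose functions $\beta_1,\beta_2$ of $(t,r)$ supported close to the two points $(\pm\tau/2,r^0)$. We take $\beta_1$ even in $t$, with $0\leq\beta_1\leq1$ and $\beta_1=1$ exactly at those points, and we take $\beta_2$ odd in $t$, with $\beta_2(\tau/2,r^0)=1$. Set
$$
K=\bar h-\beta_1(t,r)\,\eta_1(\bar h)+\ve\,(r_2-r_2^0)\,\beta_2(t,r)\,\eta_2(\bar h).
$$
The function $1-\beta_1\eta_1'$ has a positive lower bound on the support of $\eta_2'$. So for small $\ve>0$ we have $K_{\bar h}\geq0$, with equality exactly on the two tori $\{t=\pm\tau/2,\ \bar h=0,\ r=r^0\}$. Any zero or periodic orbit in $Q$ lies on these tori. There \eqref{plugfield} reads $X'=\pm\ve(\partial_{\vartheta_2}-r_2^0\,\partial_{\vartheta_1})$, which is aperiodic by the choice of $r^0$. This proves (i) and (iv).

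The set $\{\bar h=0,\ r=r^0\}$ is invariant. On it $\dot t=1-\beta_1(t,r^0)$, which vanishes at $t=-\tau/2$. This proves (ii).

Since $K$ is conserved, $\bar h$ has the same value at the entrance and the exit, which gives the inequalities in (iii). The reflection $(t,\bar h)\mapsto(-t,-\bar h)$ preserves the contact form and changes the sign of $K$, so it reverses $X'$. A trajectory with $K=0$ that crosses $Q$ meets $\{t=0\}$ at a point with $\bar h=0$, and this point is fixed by the reflection. The trajectory is therefore symmetric, and $y_1=y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{destroy}]
By Proposition \ref{breen}, $C=C(\gamma)\neq1$. Reversing $X$ if necessary, we assume $C>1$. Fix $\Lambda>1$ with $\Lambda^2<C$.

Take a flow box $Q_0=[-\tau,\tau]\times Q_0'\subset\operatorname{int}N$ as in Lemma \ref{box} which meets $\gamma$ in the segment $\{h=0,\ y=0\}$. On $Q_0$ the Hamiltonian of $X$ is $h$, and the flow preserves $h\,dt+\mu$. Since $XH=gH$, the first return map from the exit face to the entrance face multiplies $h$ by a continuous function whose value on $\gamma$ is $C$. Choose a thin neighborhood $U$ of $\gamma$ in which trajectories cross $Q_0$ once per turn and this function exceeds $\Lambda^2$. By Lemma \ref{return} there is a thinner box $Q=[-\tau,\tau]\times Q'$ such that every segment of an $X$-trajectory in $N$ with both ends in $Q$ lies in $U$. Insert the plug of Lemma \ref{plug} in $Q$.

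Suppose that the new vector field has a periodic orbit in $N$. It meets $Q$, because $\gamma$ was the only periodic orbit of $X$ in $N$, and by (i) it is not contained in $Q$. So it alternates between crossings of $Q$ and segments of $X$-trajectories in $U$.

If $h\neq0$ at some entrance to $Q$, then each crossing multiplies $|h|$ by at least $\Lambda^{-1}$ and each segment multiplies it by more than $\Lambda^2$. This is impossible on a periodic orbit. So $h=0$ at every entrance. By (iii), replacing each crossing with a straight segment produces a periodic orbit of $X$ in $N$, which must be $\gamma$. This contradicts (ii).
\end{proof}

\subsection{Trading zeros for periodic orbits}

Next we prove a Liouville analogue of Asimov's theorem on nonsingular Morse-Smale flows \cite{Asimov}.

\begin{definition}
A connected Weinstein domain $W^{2n}$ is \textbf{balanced} if $\chi(W)=0$ and, when $n=2$, its handles can be attached in the following order for some $a,c\geq0$: one $0$-handle, then $a$ handles of index $2$, then $a$ of index $1$, then $c$ of index $2$, and finally $c+1$ of index $1$.
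\end{definition}

\begin{proposition}\label{nozeros}
A balanced Weinstein domain is Liouville homotopic to a simple Liouville domain without zeros.
\end{proposition}

\begin{proof}
By Lemma \ref{moves} we may assume that all zeros are standard.

\step{Step 1: Changing an index by two}

Let $x$ be a standard zero of index $k$ in a simple domain. We claim that, by adding an exact form supported near $x$ and keeping the domain simple, we can replace $x$ by
\begin{itemize}
\item a standard zero of index $k-2$ and a periodic orbit of index $k$, if $k\geq2$; or
\item a standard zero of index $k+2$ and a periodic orbit of index $k+1$, if $k\leq n-2$.
\end{itemize}

Write $q=(w,q')\in\C\times\R^{n-2}$, so that the linear model at $x$ is $V_0=(a_0w,A'q')$. Here $a_0=-1$ in the first case and $a_0=\frac12$ in the second. Let $a_1$ be the other of these two numbers. With $s=\log|q|$, put
$$
V=\big((a(s)+i\omega(s))\,w,\ A'q'\big).
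$$
The function $a$ is monotone, equals $a_1$ near $s=-\infty$, equals $a_0$ outside a small ball, and has a single, simple zero $s_0$. The function $\omega$ is supported near $s_0$, with $\omega(s_0)\neq0$. Both may be chosen with arbitrarily small derivatives. Then the symmetric part of $DV$ is at most $\frac34$, and we apply Lemma \ref{lift}.

Let $N$ be the region between two regular levels of a Lyapunov function, containing $x$ and no other critical element. If the change is supported close enough to $x$, Lemma \ref{return} shows that every complete trajectory of the new field in $N$ stays in the coordinate chart. Since $|p|$ grows exponentially, it lies in the zero section, and since $A'$ is hyperbolic it has $q'=0$. On the $w$-plane, $\dot s=a(s)$. So the chain recurrent set in $N$ consists of the origin and the circle $\{s=s_0\}$. Both are hyperbolic and have the stated indices.

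\step{Step 2: Reducing to indices $0$ and $1$}

First raise every zero of index $0$ to index $2$. This creates a repelling periodic orbit $\gamma_0$.

Suppose $n\geq3$. By Step 1 we can arrange that every zero has index $2$ or $3$. Make all stable and unstable manifolds transverse. A dimension count shows that a trajectory from $x$ to $x'$ then forces $\ind(x)\leq\ind(x')$. Hence there is a Liouville subdomain $W_1$ containing exactly the critical elements of index at most $2$.

The domain $W$ is obtained from $W_1$ by attaching neighborhoods of stable manifolds of dimension $j\geq3$. Each is attached along a sphere $S^{j-1}$ or an $S^{j-2}$-bundle over a circle. These are connected, so $W_1$ is connected. Its core has dimension at most $2$ and cannot separate it, so $\partial W_1$ is connected as well.

Now lower the zeros of index $2$ to index $0$, and those of index $3$ to index $1$. Every critical element outside $W_1$ has an unstable manifold of positive codimension. So, after generic regluings outside $W_1$, the two stable separatrices of each zero of index $1$ cross $\partial W_1$. Since $\chi(W)=0$, there are as many sources as zeros of index $1$, and we pair them arbitrarily.

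Suppose instead that $n=2$. Let $W_1$ consist of the $0$-handle and the first $a$ handles of index $2$, and let $W_2$ consist of all but the last $c+1$ handles. Both have connected boundary. Lower every zero of index $2$ to index $0$. Then $W_1$ contains $\gamma_0$ and $a+1$ sources, and $W_2$ contains $c$ more sources. We may assume that the separatrices of the first $a$ zeros of index $1$ cross $\partial W_1$, and that those of the last $c+1$ cross $\partial W_2$. Pair the first group with sources in $W_1$ and the second group with the remaining sources.

\step{Step 3: Cancelling the pairs}

The unstable manifold of a source or of $\gamma_0$ is open, so it is not contained in the core. It therefore meets the boundary of each $W_i$ containing that element in a nonempty open set. On a connected contact manifold of dimension at least three, contact isotopies act transitively on finite ordered sets of distinct points. We can thus reglue along $\partial W_1$, and then along $\partial W_2$ if $n=2$, so that each zero of index $1$ has one separatrix coming from its paired source and the other coming from $\gamma_0$.

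The critical elements can now be ordered with $\gamma_0$ first, followed by the pairs one at a time, followed by the remaining periodic orbits. Lemma \ref{moves}(iii) removes each pair. The resulting domain is simple and has no zeros.
\end{proof}

\subsection{Liouville repellers}

We now transfer Liouville homotopies to contact flows.

\begin{definition}
A \textbf{Liouville repeller} of $X$ is a compact hypersurface $W\subset\Sigma_X$ such that $X$ points outward along $\partial W$ and $\int g\,d\nu>0$ for every invariant probability measure $\nu$ on $W$. A \textbf{Liouville attractor} is a Liouville repeller of $-X$.
\end{definition}

The first assertion below is an averaged version of the construction of the positive region in \cite[Section 3]{Breen}.

\begin{lemma}\label{replace}
Let $W$ be a Liouville repeller. For a suitable contact form $\alpha$, the restriction $\lambda=\alpha|_W$ is Liouville and $X|_W$ is a positive multiple of its Liouville vector field.

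Let $\lambda'$ be Liouville homotopic to $\lambda$, with Liouville vector field $Z'$. There is an arbitrarily thin thickening $N$ of $W$, with $X$ pointing outward along $\partial N$, in whose interior $X$ can be changed so that the following holds. The complete trajectories in $N$ form a copy of the core of $\lambda'$, and near this core
$$
\xi=\ker(dz+\lambda'),\qquad X=c\,(z\partial_z+Z')
$$
for a constant $c>0$.
\end{lemma}

\begin{proof}
Let $\varphi_s$ be the flow of $X$. Multiplying $\alpha$ by $\exp\big(-\frac1T\int_0^T(T-s)\,g\circ\varphi_{-s}\,ds\big)$ replaces $g$ by $g_T=\frac1T\int_0^Tg\circ\varphi_{-s}\,ds$. The set $W$ is backward invariant, and limits of orbit averages are invariant measures. So for all large $T$, the function $g_T$ has a positive lower bound on $W$ which is independent of $T$. Also $Xg_T=O(1/T)$. We may therefore assume that $g>0$ and $Xg<g^2$ on $W$.

The Reeb vector field is now transverse to $W$, so $\lambda$ is Liouville and $X=gZ$ on $W$. The Reeb flow gives coordinates $N=W\times[-\ve,\ve]_z$ in which $\alpha=dz+\lambda$ and $H=zu$, with $u|_W=g$. For small $\ve$ we have $u>0$ and $u-Zu>0$ on $N$. By \eqref{monotone}, $Xz=z(u-Zu)$, so $X$ points outward along $\partial N$.

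Choose $c>\max u$ and a cutoff function $\beta$, supported in the interior of $N$ and equal to $1$ near the core, with $Z\beta\leq0$. Replace $u$ by $u_1=(1-\beta)u+\beta c$. Then
$$
u_1-Zu_1=(1-\beta)(u-Zu)+\beta c-(Z\beta)(c-u)>0.
$$
So the complete trajectories in $N$ still form the core. Moreover $H=cz$ on a smaller neighborhood $N_1=W_1\times[-\ve_1,\ve_1]$ of the core, where $W_1$ is a Liouville subdomain.

By Lemma \ref{moves}, we may write $\lambda'=\lambda+df$ on the completion, with $f$ compactly supported. Replacing $f$ by $e^{-s}f\circ\varphi^Z_s$ changes $\lambda'$ only by a diffeomorphism and a constant factor. So we may assume that $f$ is supported in the interior of $W_1$ and that $|f|,|Zf|<\ve_1/8$. Replace $H$ on $N_1$ by $c\,(z-\beta_0(z)f)$, where $\beta_0$ is a cutoff function equal to $1$ for $|z|\leq\ve_1/2$.

For $|z|\geq\ve_1/2$, the derivative $Xz=c\,(z-\beta_0(f-Zf))$ has the sign of $z$. For $|z|\leq\ve_1/2$, put $z'=z-f$. Then $\alpha=dz'+\lambda'$ and $H=cz'$, so $X=c\,(z'\partial_{z'}+Z')$. The lemma follows.
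\end{proof}

Stabilization can only increase $(-1)^n\chi(W)$. The following model decreases it by any amount, at the cost of one periodic orbit. Let $E=z\partial_z+Z_0$ be the contact dilation of $(\R\times\R^{2n},dz+\lambda_0)$, where $\lambda_0$ is the radial Liouville form and $Z_0$ is its Liouville vector field.

\begin{lemma}\label{block}
For each $b\geq0$ there is a contact vector field $X_b$ on $\R^{2n+1}$, equal to $E$ outside a compact set, with the following properties.
\begin{enumerate}[(i)]
\item $X_b$ has exactly one periodic orbit.
\item Its zeros are hyperbolic. They are a source $o$, a further $b$ positive zeros with stable manifolds of dimension $n-1$, and $b$ negative zeros with unstable manifolds of dimension $n-1$.
\item Nonconstant trajectories ending at a positive zero start at $o$. Nonconstant trajectories starting at a negative zero escape to infinity in $\Sigma_{X_b}$. Some trajectory in $\Sigma_{X_b}$ runs from $o$ to infinity.
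\end{enumerate}
\end{lemma}

\begin{proof}
Stabilize the trivial open book of the standard $S^{2n-1}$ a total of $b$ times. Its page is then a ball with $b$ handles of index $n-1$ attached. Let $Y$ be given by Lemma \ref{bookflow}. Choose a contact form $\alpha_0$ whose Reeb vector field $R_0$ is positively transverse to the pages, and put $H_0=\alpha_0(Y)$ and $g_0=dH_0(R_0)$.

Identify the symplectization of $\alpha_0$ with $\C^n\setminus0$. The Liouville form is then $\sigma(w)\alpha_0$, where $\sigma>0$ is homogeneous of degree two. View $S^{2n+1}$ as the space of rays in $\C^n_w\times\C_\zeta$. The section $\{\sigma=1\}$ identifies the complement of the circle $\{w=0\}$ with $S^{2n-1}\times\C$. Its contact form is $\alpha_0+\rho\,d\vartheta$, where $\rho=|\zeta|^2/2\sigma$ and $\vartheta=\arg\zeta$.

Choose a positive, nonincreasing function $\psi(\rho)$, equal to $1$ near $0$ and to $e^{-\rho}$ near infinity, and let $H=\psi(\rho)H_0+\rho$. The homogeneous extension of $H$ is $\sigma\psi(\rho)H_0+|\zeta|^2/2$. Its first term extends smoothly over $\{w=0,\ \zeta\neq0\}$ and vanishes there to infinite order. So $H$ defines a contact vector field $X$ on $S^{2n+1}$ for which $\{w=0\}$ is a periodic orbit. On the complement, \eqref{cvf} gives
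$$
X=\psi\,Y-\rho\psi'H_0\,R_0+\psi g_0\,\rho\,\partial_\rho+(1+\psi'H_0)\,\partial_\vartheta.
$$

The set $\{H_0=0\}$ is invariant. Off this set $X\theta$ has the sign of $\sin\theta$, because $\psi'\leq0$, so there are no zeros or periodic orbits there. On this set, trajectories project to reparametrized trajectories of $Y$. A zero or periodic orbit must therefore project to a zero of $Y$. There $g_0\neq0$, which forces $\rho=0$. Thus $\{w=0\}$ is the only periodic orbit, and the zeros of $X$ are those of $Y$ in the invariant sphere $\{\rho=0\}$.

The two additional eigenvalues at a zero are $g_0/2\pm i$. So the zeros are hyperbolic, and the stable manifolds of the positive ones and the unstable manifolds of the negative ones are the same as for $Y$. In particular $X$ has one source and one sink. The $Y$-trajectory through a generic point of the binding joins them and lies in $\Sigma_X$.

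A small ball around the sink in $\Sigma_X$ is a Liouville attractor. By Lemmas \ref{moves}(i) and \ref{replace}, and after rescaling $X$ by a constant, we may assume that $X=-E$ in a Darboux chart around the sink. The field $E$ extends to the standard sphere $\R^{2n+1}\cup\{\infty\}$ and equals $-E$ in a Darboux chart at $\infty$. By the contact disc theorem \cite[Section 2.6]{Geiges}, a contactomorphism of the sphere identifies the germs of these two charts. Removing the sink gives $X_b$.
\end{proof}

\subsection{Assembling the vector field}

\begin{proof}[Proof of Theorem \ref{main}]
The three statements share a final step, which we explain first.

\step{Step 1: Removing a balanced repeller and attractor}

Suppose that all zeros of a contact vector field $X$ lie in a Liouville repeller $W^+$ and a disjoint Liouville attractor $W^-$, and that both are balanced Weinstein domains. We claim that there is a nowhere vanishing contact vector field with the same periodic orbits as $X$.

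Apply Proposition \ref{nozeros} and Lemma \ref{replace} in disjoint thickenings $N^\pm$ of $W^\pm$. The new vector field has no zeros. No trajectory enters $N^+$ or leaves $N^-$, so any periodic orbit meeting one of these sets is contained in it. Hence the old periodic orbits are untouched. The new ones are finite in number, hyperbolic, and tangent to $\xi$.

Near the core in $N^+$ we have $X=c\,(z\partial_z+Z')$. Let $\phi$ be a Lyapunov function for $Z'$ with distinct values on the periodic orbits. Then $\phi+z^2$ is a Lyapunov function for $X$ on a product neighborhood of the core, along whose boundary $X$ points outward. Its regular levels cut this neighborhood into compact pieces containing one periodic orbit each. Apply Proposition \ref{destroy} in every piece. The vector field is unchanged near the boundaries of the pieces, so a periodic orbit meeting a piece would be contained in it. Thus none remains in $N^+$. The same argument applies to $-X$ in $N^-$, which proves the claim.

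\step{Step 2: Choosing the page, and the proofs of (b) and (c)}

Under the hypothesis of (b), stabilize until $\chi(W)=0$. The vector field of Lemma \ref{bookflow} has a copy of $W$ as a Liouville repeller, another as a Liouville attractor, and no periodic orbits. Step 1 proves (b).

For a general $M$, we choose the page as follows. If $n\geq3$, stabilize until $b:=(-1)^n\chi(W)\geq0$. If $n=2$, start from a page with $a$ handles of index $1$ and $c$ of index $2$. Stabilize $a$ times and attach the new $2$-handles first. Then $b:=\chi(W)=c+1$. In either case, further stabilizations, which we count among the last $2$-handles when $n=2$, raise $b$ to any larger value we like.

Attaching $b$ handles of index $n-1$ to $W$ produces a balanced domain. The manifold $\partial(D^*S^{n-1}\times D^4)$ has an open book whose page $D^*S^{n-1}\times D^2$ is a ball with one such handle. So the connected sum of $M$ with $b$ copies of it has a balanced page. Lemma \ref{bookflow} and Step 1 prove (c).

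\step{Step 3: The proof of (a)}

Take $W$ and $b$ as in Step 2. Outside a compact set, the trajectories of $X_b$ in $\Sigma_{X_b}$ are rays in $\{z=0\}=\R^{2n}$. By Lemma \ref{block}(iii), those coming from $o$ form a nonempty open set $O\subset S^{2n-1}$.

Make the source of $W$ standard. Near it, the core of $W$ is the cone over a proper compact subset of $S^{2n-1}$. The complement of a point in the standard sphere is standard $\R^{2n-1}$, so a contact isotopy moves this subset into $O$. After regluing along a small sphere, we may assume that it lies in $O$.

By Lemmas \ref{bookflow} and \ref{replace}, and after rescaling by a constant, $M$ has a contact vector field with no periodic orbits which equals $z\partial_z+Z$ near the core of this copy of $W$. In particular it equals $E$ near the source. Conjugate $X_b$ by the flow of $E$ so that it differs from $E$ only in a small ball, and insert it at the source. Call the result $X$. No trajectory enters the ball, so $X$ has exactly one periodic orbit.

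Order the positive zeros of $X$ as follows: first $o$, then the remaining zeros of $W$ in their given order, and then the $b$ other positive zeros of $X_b$. By the choice of $O$, every nonconstant trajectory ending at one of these starts at an earlier one. Thickening their stable manifolds in $\Sigma_X$ one after another, as in \cite[Section 3]{Breen}, gives a domain $W^+$ along whose boundary $X$ points outward. Its invariant measures are carried by positive zeros, so it is a Liouville repeller. It is Weinstein, and its handles have the indices of those of $W$, followed by $b$ handles of index $n-1$. Hence it is balanced.

A trajectory leaving a negative zero of $X_b$ follows a ray outside $O$. It therefore avoids the core of the page $\theta=0$, crosses the binding, and ends at a negative zero on the page $\theta=\pi$. Thickening the unstable manifolds of all the negative zeros gives a Liouville attractor $W^-$, disjoint from $W^+$. It is $W$ with $b$ handles of index $n-1$ attached, so it is also balanced. Step 1 now proves (a).
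\end{proof}

\section{Applications}\label{applications}

\subsection{Characteristic foliations without closed leaves}

Lemma \ref{plug} traps only a set of measure zero. To deal with infinitely many closed leaves, we first trap open sets using Liouville orbits and then follow Wilson's covering argument \cite{Wilson}.

\begin{proof}[Proof of Theorem \ref{hyp}]
Apply Lemma \ref{box} to the contact vector field of a defining function for $\Sigma$. This shows that $\Sigma$ is locally the hypersurface $\{h=0\}$ in $(\R^{2n+1},h\,dt+\mu)$, with characteristic foliation directed by $\partial_t$.

\step{Step 1: A plug that traps an open set}

Map $(t,z,y)$ to the point with the same $t$, with $h=e^{-t}z$, and with $y$ moved by the Reeb flow of $\mu$ for time $h$. This diffeomorphism pulls $h\,dt+\mu$ back to $e^{-t}(dz+e^t\mu)$. So for compactly supported $F(t,y)$, the graph $\{z=-F\}$ is a compactly supported deformation of $\{h=0\}$. Its characteristic foliation is directed by the Liouville vector field of $e^t\mu-dF$.

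Choose a Legendrian torus $T^{n-1}\subset\R^{2n-1}$. The symplectization of a standard neighborhood of it is an invariant neighborhood of the zero section in $T^*(\R\times T^{n-1})$, with Liouville form $\lambda_{\partial_t}$. Apply Lemma \ref{lift} with $V_0=\partial_t$ and
$$
V=a(t)\,\partial_t+\ve\beta(t)\Big(\partial_{q_1}+\sum_{j=2}^{n-1}\sin q_j\,\partial_{q_j}\Big).
$$
Here $a=1$ outside a compact set, $|a'|\leq\frac12$, and $a$ has exactly two zeros, both simple. The function $\beta$ is a cutoff equal to $1$ near $\{a\leq0\}$, and $\ve>0$ is small.

The resulting foliation is nonsingular and has finitely many closed leaves. The foliations given by $sF$, $0\leq s\leq1$, are also nonsingular. Consider the closed leaf over the larger zero of $a$ on which $q_j=0$ for all $j\geq2$. It is repelling, and its unstable manifold meets each slice $\{t=T\}$ with $T$ large in a nonempty open set $O$.

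Translate the deformation into $\{t>0\}$, and place its image under the contactomorphism $(t,h)\mapsto(-t,-h)$ in $\{t<0\}$. The combined deformation is supported in a box $[-T,T]\times[-A,A]\times D$, and we may take $O\subset D$. As in Lemma \ref{plug}, a leaf that crosses this box leaves with the same $y$ as it entered. A leaf that enters with $y\in O$ never leaves.

\step{Step 2: Trapping every leaf}

There are finitely many disjoint compact discs in $\Sigma$, each contained in a slice $\{t=\text{const}\}$ of a chart, which together meet every leaf. To find them, cover $\Sigma$ by finitely many compact flow boxes and treat these in turn. Each leaf segment of a box meets the discs already chosen in finitely many points, so it passes through the interior of a small disc in some slice that misses them. Finitely many such discs meet all segments of the box, and we move them to distinct slices. Thicken all the discs to disjoint, thin flow boxes.

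Next choose Heisenberg translations $\tau_i$ such that the sets $\tau_i(O)$ cover $\R^{2n-1}$ and each $\tau_i(D)$ meets fewer than $m$ of the others, for some $m$. A maximal $s$-separated set for a left invariant metric, with $s$ small, has these properties by volume comparison. The sets $\tau_i(D)$ then split into $m$ families of pairwise disjoint sets.

Divide each thin flow box into $m$ layers, one for each family. Insert copies of the plug from Step 1 by the contactomorphisms
$$
(t,h,y)\longmapsto\big(t_i+\ve t,\ r^2h/\ve,\ \delta_r\tau_i(y)\big),
$$
where $t_i$ is the middle of the appropriate layer. We use only those $i$ for which $\delta_r\tau_i(O)$ meets the disc. If first $\ve$ and then $r$ is small enough, these plugs fit in the charts, are disjoint, and have arbitrarily small diameter.

A closed leaf of the new foliation that is not contained in a plug would give a closed leaf of the old foliation, by straightening its crossings of the plugs. That leaf meets one of the discs, so it enters some plug through the trapped set. This is a contradiction. The new foliation therefore has finitely many closed leaves.

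\step{Step 3: Removing the remaining closed leaves}

Choose disjoint small flow boxes, one centered on each closed leaf. In each, replace $\{h=0\}$ by $\Sigma_{X'}$, with $X'$ as in Lemma \ref{plug}. By parts (i)--(iii) of that lemma, the resulting foliation has no closed leaves. By part (iv), the replacement is an isotopy through hypersurfaces transverse to $\xi$. Each of the two rounds of changes is supported in disjoint sets of small diameter, so the whole isotopy is $C^0$-small.
\end{proof}

\subsection{A limit of the method}

The aperiodic vector fields of Theorem \ref{main} come from flows with finitely many hyperbolic periodic orbits, all tangent to $\xi$. The index bound in Proposition \ref{breen} shows that such flows do not always exist.

\begin{proposition}\label{obstruction}
Let $X$ be a contact vector field on a closed manifold $M^{2n+1}$. Suppose that its chain recurrent set consists of finitely many hyperbolic periodic orbits, all tangent to $\xi$. Then
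$$
\sum_{i=0}^n(-1)^{n-i}\dim H_i(M;\Z/2)\leq0.
$$
In particular, no contact structure on $S^{4k+1}$ admits such a vector field.
\end{proposition}

\begin{proof}
If $C(\gamma)>1$, the direction normal to $\Sigma_X$ is expanded, so $\ind(\gamma)\leq n$ in $M$ by Proposition \ref{breen}. If $C(\gamma)<1$, the same argument for $-X$ shows that the unstable manifold has dimension at most $n$, so $\ind(\gamma)\geq n+2$.

Filter $M$ by sublevel sets of a Lyapunov function. An orbit of index $j$ contributes one generator in each of the degrees $j-1$ and $j$ to the relative homology with $\Z/2$ coefficients. These degrees are either both at most $n$ or both greater than $n$. So the alternating count of generators in degrees at most $n$ is zero, and the claim is the $n$th Morse inequality \cite{Smale}. For $S^{4k+1}$ the sum in the statement equals $1$.
\end{proof}

\end{document}
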